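\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}
\usepackage[margin=2.6cm]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cR}{\mathcal R}
\newcommand{\bX}{\mathbf X}
\newcommand{\be}{\mathbf e}
\newcommand{\bn}{\mathbf n}
\newcommand{\pf}{\noindent Proof: }
\newcommand{\eop}{\hfill\rule{2.5mm}{2.5mm}\medskip}
\newtheorem{theo}{\bf THEOREM}[section]
\newtheorem{lem}[theo]{\bf LEMMA}
\newtheorem{pro}[theo]{\bf PROPOSITION}
\newtheorem{cor}[theo]{\bf COROLLARY}
\numberwithin{equation}{section}

\begin{document}
\title{An averaged Lyapunov functional and the blow-up rate for superconformal semilinear wave equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We study the focusing wave equation in dimensions $2$ to $6$, with any power between the conformal and the Sobolev exponents, and with lower order terms. We prove that every solution blows up at the ODE rate, and is asymptotically self-similar, at all non characteristic points outside a set which meets each rectifiable curve in zero length. In this range the Antonini--Merle functional is not a Lyapunov functional at a single point. We recover its dissipation by averaging it over vertices that run along a curve.
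\end{abstract}

\section{Introduction}
We are interested in the rate of blow-up for the equation
\begin{equation}\label{eq}
\left\{\begin{array}{l}
u_{tt}=\Delta u+|u|^{p-1}u+f(u)+g(u_t),\\[1mm]
(u,u_t)|_{t=0}\in H^1_{loc}(\R^N)\times L^2_{loc}(\R^N),
\end{array}\right.
\end{equation}
where $u$ is real-valued and
\begin{equation}\label{range}
2\le N\le 6,\qquad p_c\equiv1+\frac4{N-1}<p<p_S\equiv1+\frac4{N-2}
\end{equation}
($p_S=\infty$ if $N=2$). The lower order terms, which may vanish, satisfy for some $M>0$ and $1\le q<p$
$$(H_f)\qquad |f(0)|\le M,\quad |f(u)-f(v)|\le M(1+|u|^{q-1}+|v|^{q-1})|u-v|,$$
$$(H_g)\qquad |g(0)|\le M,\quad |g(u)-g(v)|\le M|u-v|.$$
The standard local theory and the finite speed of propagation give a solution on a maximal influence domain $D_u=\{(t,x)\ |\ 0\le t<T(x)\}$ (see Alinhac \cite{A} for this notion). On compact cylinders of $D_u$, we have $(u,u_t)\in C_t(H^1\times L^2)$ and $u\in L^p_tL^{2p}_x$. We assume that $u$ blows up, so that $T$ is finite and $1$-Lipschitz. For $\delta\in(0,1)$, let
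$$\cR_\delta=\{x_0\ |\ T(x)\ge T(x_0)-\delta|x-x_0|\ \hbox{ for all } x\in\R^N\}.$$
The elements of $\cR=\bigcup_{\delta<1}\cR_\delta$ are the non characteristic points. Throughout the paper,
$$a=\frac2{p-1},\qquad \alpha=a-\frac{N-1}2,\qquad \beta=2\alpha+1 .$$
The condition on $p$ in (\ref{range}) says exactly that $-\frac12<\alpha<0$, that is, $0<\beta<1$.

Given a vertex $V=(T_0,x_0)$, the similarity variables of Antonini and Merle \cite{AM} are
\begin{equation}\label{sim}
\tau=T_0-t,\qquad y=\frac{x-x_0}{\tau},\qquad s=-\log\tau,\qquad u(t,x)=\tau^{-a}w_V(y,s).
\end{equation}
We write $w_{x_0}$ if $T_0=T(x_0)$, and we denote the unit ball of $\R^N$ by $B$. The function $w=w_V$ solves
\begin{equation}\label{eqw}
\mathcal Aw=|w|^{p-1}w+G_f+G_g,
\end{equation}
where $G_f=e^{-aps}f(e^{as}w)$, $G_g=e^{-aps}g\big(e^{(a+1)s}(w_s+y\cdot\nabla w+aw)\big)$ and
$$\mathcal Aw=w_{ss}+(2a+1)w_s+2y\cdot\nabla w_s-\dv(\nabla w-(y\cdot\nabla w)y)+2\alpha\, y\cdot\nabla w+a(a+1)w .$$
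Blow-up takes place at the rate of the ODE $u''=u^p$ when $(w,w_s)$ stays bounded in $H^1\times L^2(B)$.

For $p\le p_c$ and $f=g=0$, Merle and Zaag \cite{MZ1,MZ2,MZ3} proved this bound at every non characteristic point. Hamza and Zaag \cite{HZ1,HZ2} extended it to equation (\ref{eq}). These works rest on the functional of \cite{AM},
\begin{equation}\label{AM}
E_0(w)=\int_B\Big(\frac12w_s^2+\frac12|\nabla w|^2-\frac12(y\cdot\nabla w)^2+\frac{a(a+1)}2w^2-\frac{|w|^{p+1}}{p+1}\Big)\rho\,dy,
\end{equation}
where $\rho=(1-|y|^2)^\alpha$. For $\alpha>0$ and $f=g=0$, its derivative is $-2\alpha\int_Bw_s^2(1-|y|^2)^{\alpha-1}dy$.

For $p>p_c$, this expression diverges and has the wrong sign. Killip, Stovall and Vi\c san \cite{KSV} obtained a bound which grows exponentially in $s$. It was refined by Hamza and Zaag \cite{HZ3,HZ4}, who showed for $f=g=0$ that at any $x_0\in\cR$ and for any $k$,
\begin{equation}\label{old}
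\int_s^{s+1}\!\!\int_B\big(w_s^2+|\nabla w|^2\big)\le C_k\,s^{-k}e^{2|\alpha|s}.
\end{equation}
They predict in \cite{HZ4} that $w$ is in fact bounded (see also \cite[Section 4.1]{Z}). Kaabi \cite{K} proved this under the hypothesis that $w$ stays close to multiples of the solitons
\begin{equation}\label{kappa}
\kappa(d,y)=\big(a(a+1)\big)^{a/2}\,\frac{(1-|d|^2)^{a/2}}{(1+d\cdot y)^a},\qquad |d|<1 .
\end{equation}

Our goal is to prove the predicted bound with no hypothesis on the solution, apart from a set of points that no curve can detect. The starting point is that $p_S$ is the conformal exponent of dimension $N-1$. Accordingly, if $E_0(w_V)$ is integrated over the vertices $V$ of a spacelike line, the exponent $\alpha$ becomes $\alpha+\frac12$, which is positive precisely when $p<p_S$. The blow-up graph need not contain any line, since it is only Lipschitz. Most of our work goes into making this observation usable on Lipschitz curves.

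Recall that $\mathcal Z\subset\R^N$ is \emph{purely $1$-unrectifiable} if $\mathcal H^1\big(\mathcal Z\cap x([0,1])\big)=0$ for every Lipschitz map $x:[0,1]\to\R^N$. Our first result gives what a Lyapunov functional would give.

\begin{theo}\label{T1}{\rm(Finite dissipation for equation (\ref{eqw}))}\\
Assume (\ref{range}), $(H_f)$ and $(H_g)$, and let $u$ be a blow-up solution of (\ref{eq}). There is a purely $1$-unrectifiable set $\mathcal Z$ such that for all $x_0\in\cR\setminus\mathcal Z$,
$$\int_{-\log T(x_0)}^{\infty}\int_B(\partial_sw_{x_0})^2\,dy\,ds<\infty .$$
\end{theo}

The same estimate leads to our main result.

\begin{theo}\label{T2}{\rm(Blow-up rate for equation (\ref{eq}))}\\
The set $\mathcal Z$ can be chosen so that the following holds. For every $\delta\in(0,1)$, every $x_0\in\cR_\delta\setminus\mathcal Z$ and all $s$ large enough,
$$0<\varepsilon_0\le\|w_{x_0}(s)\|_{H^1(B)}+\|\partial_sw_{x_0}(s)\|_{L^2(B)}\le K,$$
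where $\varepsilon_0$ and $K$ depend only on $N,p,q,M,\delta$. Equivalently, up to a change of the constants, for $\tau=T(x_0)-t$ small enough,
$$\varepsilon_0\le\tau^{a-\frac N2}\|u(t)\|_{L^2(B(x_0,\tau))}+\tau^{a+1-\frac N2}\|(u_t,\nabla u)(t)\|_{L^2(B(x_0,\tau))}\le K .$$
\end{theo}

\begin{cor}\label{C3}{\rm(Blow-up profiles)}\\
i) If $x_0\in\cR\setminus\mathcal Z$, then $\partial_sw_{x_0}(s)\to0$ in $L^2(B)$. Every sequence $s_i\to\infty$ has a subsequence along which $w_{x_0}(s_i)$ converges in $H^1(B)$ to a nonzero stationary solution of $\mathcal Aw=|w|^{p-1}w$.\\
ii) Let $\mathcal M\subset\R^N$ be any Lipschitz hypersurface. For $\mathcal H^{N-1}$-almost every $x_0\in\mathcal M\cap\cR$, all these limits are of the form $\pm\kappa(d,\cdot)$.
\end{cor}

\noindent{\bf Remarks:}
\begin{enumerate}
\item The points where the conclusions of the theorems fail form a Borel set. By Fubini's theorem, it is $\mathcal H^j$-negligible on every $j$-dimensional Lipschitz submanifold, for $1\le j\le N$. Lebesgue negligibility is the weakest of these statements. The others apply also along edges of the blow-up graph, where $T$ is not differentiable.
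\item We do not settle the prediction of \cite{HZ4} completely: we do not know whether $\mathcal Z$ can be taken empty, and we give no bound on its Hausdorff dimension. Characteristic points are not treated. The restriction $N\le6$ comes from the Strichartz estimate (\ref{str}).
\end{enumerate}

The proof has three ingredients.
\begin{itemize}
\item A multiplier which crosses the light cone shows that the dissipation controls the excess of the energy over a universal constant (Proposition \ref{obs}).
\item The weight $\rho$ has to be truncated near $\partial B$. The resulting error does not accumulate in time as long as $w$ is bounded (Proposition \ref{drift}).
\item Averaged over a nearly straight curve, the dissipation is positive up to an error which is quadratic in the deviation from a line (Lemma \ref{avg}). Such errors are summable over all scales on a Lipschitz curve.
\end{itemize}
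We borrow several ideas. Correcting an energy by a virial term, and changing its weight, are devices of \cite{HZ1,HZ2,HZ4,KSV}. Our multiplier is close in spirit to the red-shift field of Dafermos and Rodnianski \cite{DR}. Lemma \ref{smooth} is a quasi-stability estimate of the kind used by Chueshov and Lasiecka \cite{CL}. The summability over scales is due to Dorronsoro \cite{Do}.

Section 2 deals with a single vertex, Section 3 with the averaged functional, and Section 4 concludes the proofs.

\section{Control of the solution by the dissipation}
We proceed in three steps. We bound time averages of the energy, we pass to bounds at each time, and we show that bounded solutions gain regularity.

Fix $\delta\in[\frac12,1)$. From now on, $c$ and $C$ are positive constants depending only on $N,p,q,M,\delta$. We call $V=(T_0,x_0)$ \emph{admissible} if $T_0>0$ and $T(x)\ge T_0-\delta|x-x_0|$ for all $x$. Then $w=w_V$ is defined for $|y|<1/\delta$ and $s\ge-\log T_0$. We set
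$$\cE=w_s^2+|\nabla w|^2+|w|^{p+1},\qquad \cD(s)=\int_Bw_s^2\,dy .$$
If in addition $V\in D_u$, then $(u,u_t)$ is bounded in $H^1\times L^2$ near $V$. Scaling and Sobolev's inequality give, for $R<1/\delta$ and locally uniformly in such $V$,
\begin{equation}\label{decay}
\int_{|y|<R}(w^2+\cE)\,dy=O(e^{-\beta s/2})\qquad\hbox{as } s\to\infty .
\end{equation}
Let $F(u)=\int_0^uf$, $\tilde F(s,w)=e^{-a(p+1)s}F(e^{as}w)$ and $\gamma=\min(1,a(p-q))$. For $s\ge0$ and $|y|\le2$,
\begin{equation}\label{pert}
\begin{array}{c}
|G_f|+|G_g|\le Ce^{-\gamma s}\big(1+|w|^p+|w_s|+|\nabla w|\big),\\[1mm]
|\tilde F|+|\partial_1\tilde F|+|wG_f|+|G_g|\big(|w|+|w_s|+|\nabla w|\big)\le Ce^{-\gamma s}(1+\cE),
\end{array}
\end{equation}
where $\partial_1\tilde F$ is the derivative in the first variable. Finally, $\langle Y,Z\rangle=Y^0Z^0-\vec Y\cdot\vec Z$ is the Minkowski product, $\partial u=(u_t,\nabla u)$ and $\square=\partial_t^2-\Delta$.

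\subsection{A multiplier crossing the light cone}
Let $\theta=\frac12-\frac1{p+1}=\frac1{N+\beta}$. For a space-time vector field $\bX$, define
$$Q_\bX=\sum_{\nu=0}^N\langle\partial\bX^\nu,\partial u\rangle\,\partial_\nu u-\theta\,(\dv\bX)\,\langle\partial u,\partial u\rangle .$$
Let $\bX\in C^3$ and a function $\vartheta\in C^2$ have compact support in the interior of $D_u$, and put $\Theta=\vartheta+\frac{\dv\bX}{p+1}$. Multiplying (\ref{eq}) by $\bX u+\Theta u$, we get
\begin{multline}\label{id}
\iint\Big(Q_\bX+\vartheta\big(\langle\partial u,\partial u\rangle+|u|^{p+1}\big)\Big)\\
=\iint\Big(\frac{u^2}2\,\square\Theta+F(u)\dv\bX-g(u_t)\bX u-\Theta u\big(f(u)+g(u_t)\big)\Big).
\end{multline}
This identity, like the energy identity (\ref{dE}) below, is justified by mollification, because $\square u\in L^1_tL^2_x$ locally.

In the coordinates $(\tau,x)$, let $S=\tau\partial_\tau+(x-x_0)\cdot\nabla$. By (\ref{sim}),
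\begin{equation}\label{Su}
Su+au=-\tau^{-a}w_s .
\end{equation}

\begin{lem}\label{field}
Let $k=\lceil2a\rceil+4$. There are $c_*>0$, $\ell>0$ with $(1+\ell)\delta<1$, and radial functions $\phi(y),\psi(y)$, each a smooth multiple of $((1+\ell)^2-|y|^2)_+^k$, such that the field $\bX_0=\tau^\beta\phi\,\partial_\tau+\tau^{\beta-1}\psi\,S$ satisfies
$$\tau^{1-\beta}Q_{\bX_0}\ge2c_*\varpi\,|\partial u|^2-C\,\mathbf 1_B(y)\,\tau^{-2}(Su)^2,\qquad \varpi=\big((1+\ell)^2-|y|^2\big)_+^{k-1}.$$
\end{lem}
\pf Put $r=|y|$ and $\Phi=\beta\phi-r\phi'$. Let $u_r$ and $\nabla_\omega u$ be the radial and angular parts of $\nabla u$. Since $\theta\dv(\tau^{\beta-1}\psi S)=\tau^{\beta-1}\psi$, the form $Q=\tau^{1-\beta}Q_{\bX_0}$ is
$$Q=\Phi\big((1-\theta)u_\tau^2+\theta|\nabla u|^2\big)-\phi'u_\tau u_r+\Big(\big((\beta-1)\psi-r\psi'\big)u_\tau-\psi'u_r\Big)(u_\tau+ru_r).$$
With $\xi_\pm=\frac12(u_\tau\pm u_r)$, this reads $Q=a_+\xi_+^2+a_-\xi_-^2+2a_0\xi_+\xi_-+\theta\Phi|\nabla_\omega u|^2$, where
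\begin{align*}
a_+&=\Phi-\phi'-(1-\beta)(r+1)\psi-(r+1)^2\psi',\\
a_-&=\beta\phi-(r-1)\phi'+(1-\beta)(r-1)\psi+(r-1)^2\psi',\\
a_0&=(1-2\theta)\Phi-(1-\beta)\psi .
\end{align*}

\emph{Outside the light cone.} On $[1,1+\ell]$, we take
$$\psi=(1+\ell-r)^k,\qquad H=-\psi',\qquad -\phi'=2(r-1)H+\frac{1-\beta}{1-2\theta}\,\psi,\qquad\phi(1+\ell)=0 .$$
In this paragraph the constants do not depend on $\ell$. As $\psi=(1+\ell-r)H/k$ and $H$ decreases, we have $c\ell H\le-\phi'\le C\ell H$ and $0\le\phi\le C\ell^2H$. Hence
$$\Phi\ge c\ell H,\qquad a_+=(4+O(\ell))H,\qquad a_0=2(1-2\theta)(r-1)H+O(\ell^2H),$$
$$a_-\ge\beta\phi+(r-1)^2H\ge c\ell^2H .$$
For the last inequality, note that $\phi\ge\ell(\ell/2)^k$ when $r\le1+\ell/2$. It follows that
$$2|a_0\xi_+\xi_-|\le(1-2\theta)\big(4H\xi_+^2+a_-\xi_-^2\big)+C\ell H(\xi_+^2+\ell^2\xi_-^2).$$
For $\ell$ small, we obtain $Q\ge cH(\xi_+^2+\ell^2\xi_-^2+\ell|\nabla_\omega u|^2)$. We fix such an $\ell$.

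\emph{Inside the light cone.} Extend $\phi$ and $\psi$ smoothly to $[0,1]$, constant near $0$, with $\phi'\le0$ and $(1-r^2)|\phi'|\le\beta\theta\phi(1)$. It suffices for this to cut off $\phi'$ close enough to $r=1$. On the hyperplane $\tau^{-1}Su=u_\tau+ru_r=0$, we have
$$Q=\Big(\beta\phi\big((1-\theta)r^2+\theta\big)+(1-\theta)r(1-r^2)\phi'\Big)u_r^2+\theta\Phi|\nabla_\omega u|^2,$$
which is positive definite for $r\le 1$. By compactness, $Q+C(u_\tau+ru_r)^2$ is uniformly positive definite on $\overline B$ when $C$ is large. \eop

For an integer $n$, we set
$$\cE_n(V)=\int_{n-1}^{n+3}\int_{|y|<1+\ell/2}\cE\,dy\,ds .$$

\begin{pro}\label{obs}{\rm(Bound on the excess of energy)}\\
There are constants $K_0\ge1$ and $S_0\ge2$ such that, for every admissible $V\in D_u$ and every integer $n_0\ge\max(S_0,3-\log T_0)$,
$$\sum_{n\ge n_0}\big(\cE_n(V)-K_0\big)_+\le C\int_{n_0}^\infty\cD\,ds+C\int_{n_0-2}^{n_0}\int_{|y|<1+\ell}\cE\,dy\,ds .$$
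\end{pro}
\pf Fix $n\ge n_0$ and let $\omega_n(s)=1/\cosh(\nu(s-n))$, with $\nu\in(0,1)$ to be chosen. Let $\omega(s)=\omega_n(s)\chi_0(s-n_0)$, where $\chi_0$ is a fixed smooth function equal to $0$ on $(-\infty,-2]$ and to $1$ on $[-1,\infty)$. We use (\ref{id}) with $\bX=\omega\bX_0$ and $\vartheta=c_*\omega\tau^{\beta-1}\varpi$. This is allowed, by (\ref{decay}), after a cut-off at large $s$.

Note that $|\bX_0|\le C\tau^\beta\varpi$ and $|\Theta|+|\dv\bX|\le C\omega_n\tau^{\beta-1}\varpi$. Since $\frac{k-3}{k-1}\ge\frac2{p+1}$, we also have $|\square\Theta|\le C\omega_n\tau^{\beta-3}\varpi^{\frac2{p+1}}$. Moreover,
$$\tau^{\beta-1}\big(|\partial u|^2+|u|^{p+1}\big)dx\,d\tau=\big((w_s+y\cdot\nabla w+aw)^2+|\nabla w|^2+|w|^{p+1}\big)dy\,ds .$$
For $s\ge n_0-1$ we have $|\omega'|\le\nu\omega$. By Lemma \ref{field} and (\ref{Su}), the density of the left-hand side of (\ref{id}) with respect to $dy\,ds$ is then at least
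$$\omega_n\Big((c-C\nu)\varpi\cE-C\varpi w^2-C\mathbf 1_Bw_s^2\Big).$$
By (\ref{pert}), that of the right-hand side is at most $C\omega_n\big(\varpi^{\frac2{p+1}}w^2+e^{-\gamma s}\varpi(1+\cE)\big)$. For $n_0-2\le s\le n_0-1$, both densities are $O(\omega_n(1+\cE))$. We fix $\nu$ small and $S_0$ large, and we absorb the terms in $w^2$ by Young's inequality. This gives
$$\cE_n(V)\le K_0+C\int_{n_0}^\infty\omega_n\cD\,ds+C\int_{n_0-2}^{n_0}\omega_n\int_{|y|<1+\ell}\cE\,dy\,ds .$$
As $\sum_n\omega_n\le C$, the result follows by summation. \eop

\subsection{From time averages to bounds at each time}
Let $\bar p=p_S$ if $3\le N\le6$, and $\bar p=p+1$ if $N=2$. On a time interval $[t_1,t_2]$ of bounded length,
\begin{equation}\label{str}
\|(U,U_t)\|_{L^\infty(H^1\times L^2)}+\|U\|_{L^{\bar p}L^{2\bar p}}\le C\|(U,U_t)(t_1)\|_{H^1\times L^2}+C\|\square U\|_{L^1L^2}.
\end{equation}
For $N\ge3$ this is a Strichartz estimate \cite{KT}, which requires $\bar p\ge2$. For $N=2$ it follows from Sobolev's inequality. By extension and finite speed of propagation, (\ref{str}) also holds on truncated backward light cones of fixed size.

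Let $B^+=B(0,1+\ell/4)$. For $\Omega=B$ or $B^+$, we put
$$\|v\|_{\Omega,n}=\sup_{n\le s\le n+1}\|(v,v_s)(s)\|_{H^1\times L^2(\Omega)}+\|v\|_{L^{\bar p}([n,n+1],L^{2\bar p}(\Omega))}.$$
We fix $c_0>0$ with the following property. For $|\tilde V-V|\le c_0e^{-n}$, the space-time regions given by $B^+\times[n,n+2]$ in the variables of $\tilde V$ all lie in one compact subset of the open region used to define $\cE_n(V)$. By scaling, $c_0$ does not depend on $n$.

\begin{lem}\label{fixed}
There is a constant $K_1$ such that, if $V$ is admissible, $n\ge\max(S_0,3-\log T_0)$ and $\cE_n(V)\le2K_0$, then for all $|\tilde V-V|\le c_0e^{-n}$,
\begin{equation}\label{good}
\|w_{\tilde V}\|_{B^+,n}+\|w_{\tilde V}\|_{B^+,n+1}\le K_1 .
\end{equation}
\end{lem}
\pf The function $U(X)=e^{-an}u(V+e^{-n}X)$ solves an equation of the form (\ref{eq}), with the same growth bounds on $f$ and $g$, in a fixed open set $\mathcal O$. We have $\int_{\mathcal O}(|\partial U|^2+|U|^{p+1})\le C$. It is enough to bound the left-hand side of (\ref{str}) on a cylinder of fixed size around each point $X_1$ of a fixed compact subset of $\mathcal O$.

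Let $\zeta\in C_c^\infty(\mathcal O)$ be nonnegative and equal to $1$ near that compact set. Let $\mathbf l=(1,\vec l\,)$ with $|\vec l\,|=1$, and let $r>0$ be small. We apply (\ref{id}) to $U$, with
$$\bX=\zeta(X)\arctan\Big(\frac{\langle\mathbf l,X-X_1\rangle}r\Big)\,\mathbf l,\qquad\Theta=0 .$$
Since $\mathbf l$ is null, $\dv\bX$ is bounded independently of $r$. The only term which is not bounded by $C(1+|\partial U|^2+|U|^{p+1})$ is the nonnegative term $r^{-1}\zeta\arctan'(\cdot)\,(\mathbf lU)^2$ in $Q_\bX$. Summing over a basis of such null vectors, we find
$$\int_{|X-X_1|<r}|\partial U|^2\le Cr .$$
Poincar\'e's inequality on dyadic balls then bounds the mean of $U^2$ on this ball by $Cr^{2-N}|\log r|^2$. Thus $U_r(X)=r^aU(X_1+rX)$ satisfies
$$\|U_r\|^2_{H^1(\{|X|<10\})}\le Cr^\beta|\log r|^2 .$$
So there is $t_1\in[-2,-1]$ at which $(U_r,\partial_tU_r)$ is $O(r^{\beta/2}|\log r|)$ in $H^1\times L^2(B(0,6))$. The lower order terms in the equation of $U_r$ carry a factor $r^\gamma$. For $r$ a small constant, (\ref{str}) and a continuity argument bound $U_r$ on the cone $\{t_1\le t\le1,\ |x|\le6-(t-t_1)\}$, which contains $[-1,1]\times B$. \eop

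We say that $n$ is \emph{good} for $\tilde V$ if (\ref{good}) holds, and \emph{bad} otherwise.

\subsection{A smoothing effect}
Let $\mu=\frac14\min(\gamma,\beta/4)$.

\begin{lem}\label{smooth}
Suppose that all the integers of $[n_1,n_2]\subset[0,\infty)$ are good for $V$, and put $\varepsilon_n=e^{-\mu(n-n_1)}$. There are numbers $0\le d_n\le C$ with
$$\sum_{n=n_1}^{n_2}d_n^2\le C\Big(1+\int_{n_1}^{n_2+2}\cD\,ds\Big)$$
such that, for $n_1\le n\le n_2$ and $s\in[n,n+1]$, we can write $w(s)=w_1+w_2$ and $w_s(s)=z_1+z_2$, where
$$\|w_1\|_{H^2(B)}\le C,\qquad\|z_1\|_{H^1(B)}\le Cd_n,\qquad\|w_2\|_{H^1(B)}+\|z_2\|_{L^2(B)}\le C\varepsilon_n .$$
\end{lem}
\pf A solution of $\mathcal Av=0$ in $B$ is a free wave written in similarity variables. Extending its data to $\R^N$ and arguing as for (\ref{decay}), we see that the flow of $\mathcal Av=0$ has norm at most $Ce^{-\beta s/4}$ on $H^1\times L^2(B)$. Duhamel's formula and (\ref{str}) then give, for any $v$ and $m\ge n_1$,
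\begin{equation}\label{lin}
\|v\|_{B,m}\le Ce^{-4\mu(m-n_1)}\|v\|_{B,n_1}+C\sum_{j=n_1}^me^{-4\mu(m-j)}\|\mathcal Av\|_{L^1([j,j+1],L^2(B))}.
\end{equation}
Fix $n$. On $B\times[n_1,n+1]$, let $\tilde w$ be one of the functions
$$w(y,s+h),\quad0<h\le1,\qquad\hbox{or}\qquad w(y+e^{s-n-1}\zeta,s),\quad|\zeta|\le\ell/4 .$$
The second one corresponds to the vertex $(T_0,x_0+e^{-n-1}\zeta)$. In both cases, $\|\tilde w\|_{B,j}\le C$ for $n_1\le j\le n$. By (\ref{pert}), $\mathcal A\tilde w-|\tilde w|^{p-1}\tilde w$ is $O(e^{-\gamma j})$ in $L^1([j,j+1],L^2(B))$, and the same is true of $w$.

Let $v=\tilde w-w$ and $b_j=\|v\|_{L^2(B\times[j,j+1])}$. We use H\"older's inequality, and we interpolate $L^pL^{2p}$ between $L^1L^2$ and $L^{\bar p}L^{2\bar p}$. For any $\epsilon>0$, this gives
$$\|\mathcal Av\|_{L^1([j,j+1],L^2(B))}\le\epsilon\|v\|_{B,j}+C_\epsilon b_j+Ce^{-\gamma j}.$$
Insert this in (\ref{lin}), multiply by $e^{2\mu m}$ and sum over $n_1\le m\le n$. For $\epsilon$ small, the terms containing $\epsilon$ are absorbed, and we get
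\begin{equation}\label{quasi}
\|v\|_{B,n}\le C\varepsilon_n^2+C\sum_{j=n_1}^ne^{-2\mu(n-j)}b_j .
\end{equation}
For the shift in time, $b_j\le h\big(\int_j^{j+2}\cD\big)^{1/2}$. We define
$$d_n=\varepsilon_n+\sum_{j=n_1}^ne^{-2\mu(n-j)}\Big(\int_j^{j+2}\cD\,ds\Big)^{1/2}.$$
These numbers are bounded, and Young's convolution inequality gives the bound on $\sum d_n^2$. By (\ref{quasi}), $\|v\|_{B,n}\le C\varepsilon_nd_n$ for all $h\le\varepsilon_n$. Hence we can take
$$z_1=\frac{w(s+\varepsilon_n)-w(s)}{\varepsilon_n}=\frac1{\varepsilon_n}\int_0^{\varepsilon_n}w_s(s+h)\,dh .$$
For the shift in space, $b_j\le C|\zeta|$. So (\ref{quasi}) gives $\|w(\cdot+\zeta,s)-w(\cdot,s)\|_{H^1(B)}\le C\varepsilon_n$ for $|\zeta|\le\ell\varepsilon_n/12$. We take for $w_1$ the mollification of $w(s)$ at the scale $\ell\varepsilon_n/12$. \eop

\section{An averaged Lyapunov functional for equation (\ref{eqw})}
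We first truncate the functional (\ref{AM}) and estimate the error that this creates. We then average its dissipation along a curve, and finally we combine the two.

Fix a direction $\be=(e^0,\vec e\,)$ with
\begin{equation}\label{dir}
|e^0|\le\delta|\vec e\,|,\qquad\langle\be,\be\rangle=-1 .
\end{equation}
The vector $\bn=(|\vec e\,|,\ e^0\vec e/|\vec e\,|)$ satisfies $\langle\bn,\bn\rangle=1$ and $\langle\bn,\be\rangle=0$. The affine function $b(y)=\langle\bn,(1,-y)\rangle$ lies between $c$ and $C$ on $B$. The constants below are uniform in $\be$, and $C_\eta$ may also depend on the small parameter $\eta>0$.

\subsection{The truncated functional}
Let $\chi$ be smooth and nondecreasing, with $\chi=0$ on $(-\infty,1]$ and $\chi=1$ on $[2,\infty)$. We set
$$R_\eta(z,b)=z_+^\alpha\,\chi\Big(\frac z{\eta b^2}\Big),\qquad\rho_\eta(y)=R_\eta(1-|y|^2,b(y)),\qquad k_\eta(y)=2\partial_zR_\eta(1-|y|^2,b(y)),$$
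where $R_\eta=0$ for $z\le0$. Thus $\rho_\eta\in C_c^\infty(B)$, and $\rho_\eta=\rho$ outside the layer
$$A_\eta=\{y\in B\ |\ 1-|y|^2\le2\eta\, b(y)^2\},$$
whose thickness is $O(\eta)$. We have $2z\partial_zR_\eta+b\,\partial_bR_\eta=2\alpha R_\eta$, and $\partial_bR_\eta$ is $O(\eta^\alpha)$ and vanishes outside the layer. Therefore
\begin{equation}\label{rho}
2\alpha\rho_\eta-y\cdot\nabla\rho_\eta=k_\eta+O(\eta^\alpha\mathbf 1_{A_\eta}),\qquad\nabla\rho_\eta=-k_\eta\, y+O(\eta^\alpha\mathbf 1_{A_\eta}).
\end{equation}
Let $E_\eta(s)$ be the functional (\ref{AM}) with $\rho_\eta$ in place of $\rho$, minus $\int_B\tilde F(s,w)\rho_\eta\,dy$. Put $\hat k=2\alpha\rho_\eta-y\cdot\nabla\rho_\eta$. Multiplying (\ref{eqw}) by $\rho_\eta w_s$, we obtain
$$\frac{dE_\eta}{ds}=-\int_B\hat k\,w_s^2-\int_Bw_s\,(\nabla\rho_\eta+\hat k\,y)\cdot\nabla w+P_\eta,\qquad P_\eta=\int_B(G_gw_s-\partial_1\tilde F)\rho_\eta .$$
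We define $J_\eta$ by writing this as
\begin{equation}\label{dE}
\frac{dE_\eta}{ds}=-\int_Bk_\eta w_s^2\,dy+J_\eta+P_\eta .
\end{equation}
By (\ref{rho}) and (\ref{pert}),
\begin{equation}\label{JP}
|J_\eta|\le C\eta^\alpha\int_{A_\eta}\cE\,dy,\qquad|P_\eta|\le C\eta^\alpha e^{-\gamma s}\int_B(1+\cE)\,dy .
\end{equation}
The bound on $J_\eta$ is not integrable in time, even for a bounded solution. The next result replaces it. Let $L(\eta)$ be the least integer such that $e^{-\mu L(\eta)}\le\eta^2$.

\begin{pro}\label{drift}{\rm(The truncation error does not accumulate)}\\
Suppose that all the integers of $[n_1,n_2]\subset[0,\infty)$ are good for $V$, and that $n_2\ge n_1+L(\eta)$. Then
$$\Big|\int_{n_1+L(\eta)}^{n_2+1}J_\eta\,ds\Big|+\int_{n_1+L(\eta)}^{n_2+1}\int_{A_\eta}w_s^2\,dy\,ds\le C\eta^{\beta/2}\Big(1+\int_{n_1}^{n_2+2}\cD\,ds\Big).$$
\end{pro}
\pf We remove the truncation gradually as time goes on. For $j\ge0$, let
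$$\eta_j=2^{-j}\eta,\qquad m_j=\min\big(n_1+L(\eta_j),\,n_2+1\big),\qquad I_j=\int_{m_j}^{n_2+1}J_{\eta_j}\,ds .$$
Then $0\le m_{j+1}-m_j\le C$, and $I_j=0$ for large $j$. In the notation of Lemma \ref{smooth},
\begin{equation}\label{eps}
\sum_{m_j\le n\le n_2}\varepsilon_n\le C\eta_j^2 .
\end{equation}
The trace inequality on spheres gives $\int_{A_\eta}|\varphi|\le C\eta\|\varphi\|_{W^{1,1}(B)}$. We apply it to $z_1^2$, $|\nabla w_1|^2$ and $|w_1|^{p+1}$, using $H^2\subset W^{1,p+1}$. For $m_j\le n\le n_2$ and $s\in[n,n+1]$, Lemma \ref{smooth} then yields
\begin{equation}\label{layer}
\int_{A_{\eta_j}}z_1^2\le C\eta_jd_n^2,\qquad\int_{A_{\eta_j}}w_s^2\le C(\eta_jd_n^2+\varepsilon_n^2),\qquad\int_{A_{\eta_j}}(1+\cE)\le C\eta_j .
\end{equation}
The second inequality, with $j=0$, takes care of the term in $w_s^2$ in the statement.

Let $\tilde\rho=\rho_{\eta_j}-\rho_{\eta_{j+1}}$ and $\tilde k=k_{\eta_j}-k_{\eta_{j+1}}$. Subtracting the two identities (\ref{dE}), we get
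$$I_j-I_{j+1}=\int_{m_j}^{m_{j+1}}J_{\eta_j}\,ds+\Big[E_{\eta_j}-E_{\eta_{j+1}}\Big]_{m_{j+1}}^{n_2+1}+\int_{m_{j+1}}^{n_2+1}\Big(P_{\eta_{j+1}}-P_{\eta_j}+\int_B\tilde k\,w_s^2\Big)ds .$$
We have $|\tilde\rho|\le C\eta_j^\alpha\mathbf 1_{A_{\eta_j}}$. By (\ref{JP}) and (\ref{layer}), the first two terms are $O(\eta_j^{1+\alpha})$. So is the integral of the terms $P$, by (\ref{eps}), because $e^{-\gamma n}\le\varepsilon_n$.

For the last term, we know that $|\tilde k|\le C\eta_j^{\alpha-1}$, and (\ref{rho}) gives $\tilde k=-y\cdot\nabla\tilde\rho+O(\eta_j^\alpha\mathbf 1_{A_{\eta_j}})$. We replace $w_s$ by $z_1$ and integrate by parts:
$$\Big|\int_B\tilde k\,w_s^2\Big|\le C\eta_j^{\alpha-1}\varepsilon_n+C\eta_j^\alpha\int_{A_{\eta_j}}\big(z_1^2+|z_1||\nabla z_1|\big)\le C\eta_j^{\alpha-1}\varepsilon_n+C\eta_j^{\alpha+\frac12}d_n^2 .$$
With (\ref{eps}), we conclude that $|I_j-I_{j+1}|\le C\eta_j^{\beta/2}(1+\sum d_n^2)$. Since $\beta>0$, we can sum over $j$. \eop

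\subsection{Positivity of the averaged dissipation}
For $Y$ in the open forward light cone, let
$$\cK(Y)=\Big(2\partial_zR_\eta-\frac\beta{b^2}R_\eta\Big)(z,b),\qquad\hbox{where } z=\langle Y,Y\rangle\hbox{ and } b=\langle\bn,Y\rangle .$$
Let $\cK=0$ elsewhere. This function is smooth away from $0$ and homogeneous of degree $\beta-3$. Since $\rho\ge1$, there is a constant $c_1\in(0,1)$ such that
\begin{equation}\label{kK}
k_\eta(y)\ge\cK(1,-y)+c_1\mathbf 1_{B\setminus A_\eta}(y)\qquad\hbox{on } B.
\end{equation}

\begin{lem}\label{line}
If the line $Y+\R\be$ avoids $0$ and $Z$ is an affine function of $\sigma$, then $\int_\R\cK(Y+\sigma\be)Z(\sigma)^2d\sigma\ge0$.
\end{lem}
\pf We may assume that $\langle Y,\be\rangle=0$ and that the line meets the forward cone. Then $Y$ lies in that cone, and $z=\langle Y,Y\rangle\le b^2$, where $b=\langle\bn,Y\rangle$. Along the line, the arguments of $R_\eta$ are $(z-\sigma^2,b)$. Let
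$$\bar R(z)=\int_\R R_\eta(z-\sigma^2,b)\,d\sigma=z^{\beta/2}\int_{-1}^1(1-\sigma^2)^\alpha\,\chi\Big(\frac{z(1-\sigma^2)}{\eta b^2}\Big)d\sigma .$$
Since $\chi$ is nondecreasing, $\int2\partial_zR_\eta\,d\sigma=2\bar R'\ge\beta\bar R/z$. An integration by parts gives $\int2\sigma^2\partial_zR_\eta\,d\sigma=\bar R$. Write $Z=Z_0+Z_1\sigma$. The odd terms vanish, and $\sigma^2\le z$ on the support. So the integral is at least
$$\bar R\Big(\frac\beta zZ_0^2+Z_1^2\Big)-\frac\beta{b^2}\bar R\,\big(Z_0^2+zZ_1^2\big),$$
which is nonnegative because $0<\beta<1$ and $z\le b^2$. \eop

Now let $V:\R\to\R^{1+N}$ be a Lipschitz curve such that
\begin{equation}\label{curve}
|\dot V-\be|\le\lambda\ \hbox{ a.e.},\qquad\dot V=\be\ \hbox{ outside a bounded set},
\end{equation}
where $0<\lambda\le\eta$. We measure its deviation from a line by
$$\Omega(\sigma,r)^2=\inf_{\Lambda\ \mathrm{affine}}\ \frac1{r^3}\int_{\sigma-r}^{\sigma+r}|V-\Lambda|^2 .$$
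We have
\begin{equation}\label{dor}
\Omega\le C\lambda,\qquad\int_\R\int_0^\infty\Omega(\sigma,r)^2\,\frac{dr}r\,d\sigma\le C\|\dot V-\be\|_{L^2(\R)}^2<\infty .
\end{equation}
The first bound is clear. The second is the $L^2$ case of Dorronsoro's estimate \cite{Do}, applied to $V(\sigma)-\sigma\be$. In this case it is a consequence of Plancherel's formula.

Given a point $X$ of space-time, let $Y_\sigma=V(\sigma)-X$, and let $\Sigma(X)$ be the set of $\sigma$ such that $Y_\sigma$ lies in the open forward light cone. For such $\sigma$, we have $Y_\sigma=\tau_\sigma(1,-y_\sigma)$, where $(\tau_\sigma,y_\sigma)$ are the coordinates (\ref{sim}) of $X$ for the vertex $V(\sigma)$.

\begin{lem}\label{avg}
For $\eta$ small enough, the following holds, with a constant $C_1$.\\
i) If $\sigma_1,\sigma\in\Sigma(X)$, then $|\sigma-\sigma_1|+\tau_\sigma\le C\tau_{\sigma_1}$. The set $\{\sigma\in\Sigma(X)\ |\ y_\sigma\in A_\eta\}$ has measure at most $C\sqrt\eta\,\tau_{\sigma_1}$.\\
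ii) If $Z(\sigma)=Z_0-\xi\cdot Y_\sigma$, with $Z_0\in\R$ and $\xi\in\R^{1+N}$, then
$$\int_\R\cK(Y_\sigma)Z^2d\sigma\ge-C_\eta\int_{\Sigma(X)}\Big(\lambda\,\tau_\sigma^{\beta-3}Z^2+\frac1\lambda\,\Omega(\sigma,C_1\tau_\sigma)^2\,\tau_\sigma^{\beta-1}|\xi|^2\Big)d\sigma .$$
\end{lem}
\pf i) Put $r=\tau_{\sigma_1}$. For $\sigma\in\Sigma(X)$, we have $|\vec Y_\sigma-\vec Y_{\sigma_1}|\le2r+|\tau_\sigma-r|$. By (\ref{dir}) and (\ref{curve}), this gives $(1-\delta-2\lambda)|\sigma-\sigma_1|\le2r$, and the first claim follows.

The same argument applies to the line $\bar Y_\sigma=Y_{\sigma_1}+(\sigma-\sigma_1)\be$. Thus $Y_\sigma$ and $\bar Y_\sigma$ can be in the forward cone only for $\sigma$ in an interval $\mathcal J=[\sigma_1-C_2r,\sigma_1+C_2r]$. On $\mathcal J$, we have $|Y_\sigma-\bar Y_\sigma|\le C\lambda r$. If $y_\sigma\in A_\eta$, it follows that $|\langle\bar Y_\sigma,\bar Y_\sigma\rangle|\le C\eta r^2$. As $\langle\bar Y_\sigma,\bar Y_\sigma\rangle$ is a quadratic polynomial with leading coefficient $-1$, the second claim follows.

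ii) We may choose $\sigma_1$ with $\cK(Y_{\sigma_1})\ne0$, since otherwise there is nothing to prove. Then $\langle Y_{\sigma_1},Y_{\sigma_1}\rangle\ge c\eta r^2$. So $\Sigma(X)$ contains an interval $\mathcal J'$ of length $c\eta r$ centered at $\sigma_1$, on which $r/2\le\tau_\sigma\le2r$. The direction $\be$ makes a positive angle with the light cone, so $|\bar Y_\sigma|\ge cr$. Hence on $\mathcal J$,
$$|\cK(Y_\sigma)|\le C_\eta r^{\beta-3},\qquad|\cK(Y_\sigma)-\cK(\bar Y_\sigma)|\le C_\eta\lambda r^{\beta-3}.$$
In the definition of $Z$, replace $V$ by its best affine approximation in $L^2(\mathcal J)$. This gives an affine function $\bar Z$. With $C_1=2(C_2+1)$, the number $\Delta=\|Z-\bar Z\|_{L^2(\mathcal J)}$ satisfies
\begin{equation}\label{Delta}
\Delta^2\le Cr^3|\xi|^2\,\Omega(\sigma,C_1\tau_\sigma)^2\qquad\hbox{for all }\sigma\in\mathcal J'.
\end{equation}
By Lemma \ref{line}, $\int\cK(\bar Y_\sigma)\bar Z^2\ge0$. Therefore
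$$\int_\R\cK(Y_\sigma)Z^2\ge-C_\eta r^{\beta-3}\Big(\lambda\|\bar Z\|_{L^2(\mathcal J)}^2+\Delta\|\bar Z\|_{L^2(\mathcal J)}+\Delta^2\Big).$$
Since $\bar Z$ is affine, $\|\bar Z\|_{L^2(\mathcal J)}\le C_\eta\|\bar Z\|_{L^2(\mathcal J')}\le C_\eta(\|Z\|_{L^2(\mathcal J')}+\Delta)$. The last bracket is thus at most $C_\eta(\lambda\|Z\|^2_{L^2(\mathcal J')}+\lambda^{-1}\Delta^2)$. We conclude by averaging (\ref{Delta}) over $\mathcal J'$. \eop

\subsection{A bound on the total dissipation}
We write $\cD(\sigma,s)$ and $\cE_n(\sigma)$ for the quantities attached to the vertex $V(\sigma)$.

\begin{pro}\label{main}
There is $\lambda=\lambda(N,p,q,M,\delta)>0$ with the following property. Let $V$ satisfy (\ref{curve}), and let $I$ be a compact interval such that $V(\sigma)$ is admissible for all $\sigma\in I$ and $V(\partial I)\subset D_u$. Then, for $n_0$ large enough,
\begin{equation}\label{total}
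\int_I\Big(\int_{n_0}^\infty\cD(\sigma,s)\,ds+\sum_{n\ge n_0}\big(\cE_n(\sigma)-K_0\big)_+\Big)d\sigma<\infty .
\end{equation}
\end{pro}
\pf We replace $V$ by $V-(h,0)$, with $h>0$ small. All the vertices are then admissible and lie in $D_u$. By (\ref{decay}), the quantities
$$\mathbf D=\int_I\int_{n_0}^\infty\cD\,ds\,d\sigma,\qquad\mathbf N=\int_I\sum_{n\ge n_0}(\cE_n-K_0)_+\,d\sigma$$
are finite. By Fatou's lemma, it is enough to bound them independently of $h$.

We denote by $C'$ any constant which is independent of $h$. It may depend on $u$, $V$, $I$, $\eta$, $\lambda$ and $n_0$. For $\sigma\in I$, $|y|\le1+\ell$ and $s$ in a bounded set, we stay in a compact subset of $D_u$ which does not depend on $h$. So any bounded range of $s$ contributes at most $C'$ to the integrals below. In particular, Proposition \ref{obs} gives
\begin{equation}\label{ND}
\mathbf N\le C\mathbf D+C'.
\end{equation}
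We integrate (\ref{dE}) over $I\times[n_0,\infty)$. By (\ref{decay}), $E_\eta(s)\to0$ as $s\to\infty$. With (\ref{kK}), we obtain
\begin{equation}\label{start}
c_1\mathbf D\le C'+\underbrace{\iint P_\eta}_{\mathbf A_1}+\underbrace{\iint\Big(-\int_B\cK(1,-y)w_s^2\Big)}_{\mathbf A_2}+\underbrace{\iint\Big(J_\eta+c_1\int_{A_\eta}w_s^2\Big)}_{\mathbf A_3}.
\end{equation}

\emph{Estimate of $\mathbf A_1$.} By (\ref{JP}),
\begin{equation}\label{A1}
\mathbf A_1\le C_\eta\int_I\sum_{n\ge n_0}e^{-\gamma n}(1+\cE_n)\,d\sigma\le C'+C_\eta e^{-\gamma n_0}\mathbf N .
\end{equation}

\emph{Estimate of $\mathbf A_2$.} Let $Z(\sigma,X)=au(X)-Y_\sigma\cdot\partial u(X)$. By (\ref{Su}), $Z=-\tau_\sigma^{-a}w_s$. Hence
$$\tau_\sigma^{\beta-3}Z^2dX=w_s^2\,dy\,ds,\qquad\tau_\sigma^{\beta-1}|\partial u|^2dX\le C(1+\cE)\,dy\,ds .$$
Thus $-\mathbf A_2$ is the integral of $\cK(Y_\sigma)Z^2$ over the set
$$\mathcal U=\{(\sigma,X)\ |\ \sigma\in I\cap\Sigma(X),\ \tau_\sigma\le e^{-n_0}\}.$$
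For the points $X$ such that $\Sigma(X)\times\{X\}\subset\mathcal U$, we integrate first in $\sigma$ and use Lemma \ref{avg} ii). By Lemma \ref{avg} i), the remaining pairs of $\mathcal U$ satisfy $s\le n_0+C$ or $\dist(\sigma,\partial I)\le Ce^{-s}$. This set of $(\sigma,s)$ has finite measure. On it, $\cD$ is bounded independently of $h$, because $V(\partial I)\subset D_u$ already for $h=0$. So these pairs contribute at most $C'$. Since $\Omega(\sigma,r)\le C\Omega(\sigma,r')$ for $r\le r'\le3r$, we get
$$\mathbf A_2\le C'+C_\eta\lambda\mathbf D+\frac{C_\eta}\lambda\int_I\sum_{n\ge n_0}\Omega(\sigma,C_1e^{-n})^2(1+\cE_n)\,d\sigma .$$
Write $1+\cE_n\le2K_0+(\cE_n-K_0)_+$. We use the second bound of (\ref{dor}) for the first part, and the first bound for the second part. This gives
\begin{equation}\label{A2}
\mathbf A_2\le C'+C_\eta\lambda(\mathbf D+\mathbf N).
\end{equation}

\emph{Estimate of $\mathbf A_3$.} Let $L=L(\eta)$. The range $s\le n_0+L$ contributes at most $C'$. Let $\mathcal B$ be the set of $(\sigma,n)$, with $n\ge n_0+L$, such that some integer of $[n-L,n]$ is bad for $V(\sigma)$. We treat the interval $s\in[n,n+1]$ according to whether $(\sigma,n)$ is in $\mathcal B$ or not.

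Fix $\sigma$ and split the good integers $n\ge n_0$ into maximal blocks $[n_1,n_2]$. The integers $n\ge n_0+L$ with $(\sigma,n)\notin\mathcal B$ are exactly those of the intervals $[n_1+L,n_2]$. By Lemma \ref{fixed}, a bad $n$ has $\cE_n>2K_0$. So there are at most $1+\sum(\cE_n-K_0)_+$ blocks. We apply Proposition \ref{drift} to each of them, letting $n_2\to\infty$ for an infinite block. The total contribution of the complement of $\mathcal B$ is at most
\begin{equation}\label{A3a}
C\eta^{\beta/2}\big(|I|+\mathbf N+\mathbf D\big).
\end{equation}

To treat $\mathcal B$, fix $n$ and cut $I$ into intervals $Q$ of length comparable to $e^{-n}$, such that $V(Q)$ has diameter at most $c_0e^{-n}$. Let $\sigma_*\in Q$. For every $\sigma\in Q$, the region $B\times[n,n+1]$ of $V(\sigma)$ lies in the region which defines $\cE_n(\sigma_*)$. At a given point of space-time, the two values of $1+\cE$ are comparable. By Fubini's theorem and Lemma \ref{avg} i),
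\begin{equation}\label{fub}
\int_Q\int_n^{n+1}\int_{A_\eta}\cE\,dy\,ds\,d\sigma\le C\sqrt\eta\,|Q|\,\big(1+\cE_n(\sigma_*)\big).
\end{equation}
Suppose that $Q\times\{n\}$ meets $\mathcal B$. Then some $m\in[n-L,n]$ is bad for a vertex within distance $c_0e^{-m}$ of $V(\sigma_*)$. By Lemma \ref{fixed}, $\cE_m(\sigma_*)>2K_0$. Hence
$$1+\cE_n(\sigma_*)\le3\sum_{j=n-L}^n\big(\cE_j(\sigma_*)-K_0\big)_+\qquad\hbox{for all }\sigma_*\in Q .$$
We average (\ref{fub}) over $\sigma_*\in Q$ and sum over these $Q$ and over $n$. By (\ref{JP}), the contribution of $\mathcal B$ is at most
\begin{equation}\label{A3b}
C\eta^{\alpha+\frac12}(L+1)\mathbf N\le C\eta^{\beta/2}|\log\eta|\,\mathbf N .
\end{equation}

\emph{Conclusion.} From (\ref{ND})--(\ref{A3a}) and (\ref{A3b}),
$$c_1\mathbf D\le C'+\Big(C\eta^{\beta/2}|\log\eta|+C_\eta\lambda+C_\eta e^{-\gamma n_0}\Big)\mathbf D .$$
We choose $\eta$, then $\lambda$, then $n_0$, so that the bracket is at most $c_1/2$. Since $\mathbf D$ is finite, we get $\mathbf D\le C'$, and then $\mathbf N\le C'$ by (\ref{ND}). \eop

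\section{Boundedness of the solution and blow-up profiles}
It remains to cover an arbitrary curve of the blow-up graph by curves to which Proposition \ref{main} applies. Let $x:[0,1]\to\R^N$ be Lipschitz, and let $\Gamma(\sigma)=\big(T(x(\sigma)),x(\sigma)\big)$. The set $E_0=\{\sigma\ |\ x(\sigma)\in\cR_\delta\}$ is closed.

\begin{lem}\label{cover}
Almost every $\sigma\in E_0$ with $\dot x(\sigma)\ne0$ belongs to one of countably many compact sets $E$ with the following property. After a linear change of the parameter, $\Gamma$ coincides on $E$ with a curve $V$ as in Proposition \ref{main}, and $E$ lies in the interior of $I$.
\end{lem}
\pf Let $\epsilon=\lambda/8$. Almost every such $\sigma$ is a point of density of $E_0$ at which $\Gamma$ is differentiable. Since $x(\sigma)\in\cR_\delta$, we have $|\dot\Gamma^0(\sigma)|\le\delta|\dot x(\sigma)|$. So $\dot\Gamma(\sigma)$ is a positive multiple of a vector satisfying (\ref{dir}).

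We can therefore choose a rational dilation of the parameter, a vector $\be$ in a countable dense subset of those satisfying (\ref{dir}), and a short interval $I$ with rational ends, such that $\sigma$ lies in the middle half of $I$ and, for all $\sigma'\in I$,
\begin{equation}\label{flat}
|\Gamma(\sigma')-\Gamma(\sigma)-(\sigma'-\sigma)\be|\le\epsilon|\sigma'-\sigma|,\qquad\dist\big(\Gamma(\sigma'),\Gamma(E_0)\big)\le\epsilon|\sigma'-\sigma| .
\end{equation}
There are countably many choices. For each of them, let $E$ be the compact set of all $\sigma\in E_0$ in the closed middle half of $I$ which satisfy (\ref{flat}).

Let $\tilde V$ be the continuous curve which equals $\Gamma$ on $E$, is affine on the bounded components of $\R\setminus E$, and has derivative $\be$ on the two others. By (\ref{flat}), $\tilde V(\sigma)-\sigma\be$ is $\epsilon$-Lipschitz. Let $d(\sigma)=\dist(\sigma,E)$ on $I$, extended continuously by constants. We lower $\tilde V$ in the gaps by setting
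$$V(\sigma)=\tilde V(\sigma)-\big(7\epsilon\, d(\sigma),0\big).$$
This curve satisfies (\ref{curve}).

Let $\sigma\in I$ and $V(\sigma)=(T_0,x_0)$. By (\ref{flat}), $\tilde V(\sigma)$ is within $2\epsilon d(\sigma)$ of $\Gamma(\sigma)$, hence within $3\epsilon d(\sigma)$ of a point $(T(x_1),x_1)$ with $x_1\in\cR_\delta$. Thus, for all $x$,
$$T(x)\ge T(x_1)-\delta|x-x_1|\ge T_0+\epsilon\, d(\sigma)-\delta|x-x_0| .$$
Also $T_0>0$ if $I$ is short. So $V(\sigma)$ is admissible. It lies in $D_u$ whenever $d(\sigma)>0$, in particular on $\partial I$. \eop

\noindent{\bf Proof of Theorems \ref{T1} and \ref{T2}}\\
Let $\mathcal Z_\delta$ be the set of $x_0\in\cR_\delta$ such that, for the vertex $(T(x_0),x_0)$, either $\int^\infty\cD\,ds=\infty$ or $\cE_n>2K_0$ for infinitely many $n$. By Lemma \ref{cover} and (\ref{total}), $\dot x(\sigma)=0$ for almost every $\sigma$ such that $x(\sigma)\in\mathcal Z_\delta$. The area formula gives $\mathcal H^1(\mathcal Z_\delta\cap x([0,1]))=0$. Therefore the union $\mathcal Z$ of the sets $\mathcal Z_\delta$ over the rational $\delta\in[\frac12,1)$ is purely $1$-unrectifiable.

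Since $\cR_\delta$ increases with $\delta$, it is enough to consider these values of $\delta$. Theorem \ref{T1} follows at once. If $x_0\in\cR_\delta\setminus\mathcal Z$, Lemma \ref{fixed} shows that all large $n$ are good, which is the upper bound of Theorem \ref{T2}.

The lower bound is classical, and holds at every non characteristic point (see \cite[Lemma 3.1]{MZ3} and \cite{HZ1,HZ4}). If the norm were small at some large $s$, it would be small on a slightly larger ball, and the small data theory would extend $u$ beyond $(T(x_0),x_0)$. \eop

\noindent{\bf Proof of Corollary \ref{C3}}\\
i) We apply Lemma \ref{smooth} with $n_2\to\infty$. By Theorem \ref{T1}, $d_n\to0$. Hence $w_s(s)\to0$ in $L^2(B)$, and $w(s)$ is precompact in $H^1(B)$ as $s\to\infty$. If $w(s_i)\to w_\infty$, then $w(s_i+s)\to w_\infty$ locally uniformly in $s$. By (\ref{pert}), we can pass to the limit in (\ref{eqw}). The lower bound of Theorem \ref{T2} gives $w_\infty\ne0$.

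To $w_\infty$ corresponds the self-similar solution $U_\infty(t,x)=(-t)^{-a}w_\infty(-x/t)$ in the cone $\{|x|<-t\}$. Along a subsequence, it is the limit in $H^1_{loc}$ of the functions $U_n(X)=e^{-an}u\big((T(x_0),x_0)+e^{-n}X\big)$.

ii) We first return to a curve $V$ and a set $E$ given by Lemma \ref{cover}. By (\ref{total}), the series in $n$ of the functions
$$\int_{n-1}^{n+2}\Big(\cD(\sigma,s)+e^n\int_{I\cap\{|\sigma'-\sigma|\le e^{-n}\}}\cD(\sigma',s)\,d\sigma'\Big)ds$$
is integrable on $I$. So these functions tend to $0$ for almost every $\sigma$. Take such a $\sigma\in E$, with $x_0=x(\sigma)\notin\mathcal Z$ and $\dot V(\sigma)=\dot\Gamma(\sigma)$. Let $\mathcal C$ be a compact subset of $\{|x|<-t,\ e^{-1}<-t<1\}$, and let $\sigma'=\sigma+ze^{-n}$, with $|z|$ small depending on $\mathcal C$. In the notation used for $\mathbf A_2$, we have $Z(\sigma,\cdot)-Z(\sigma',\cdot)=(V(\sigma')-V(\sigma))\cdot\partial u$. Therefore
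$$\int_{\mathcal C}\big|e^n\big(V(\sigma')-V(\sigma)\big)\cdot\partial U_n\big|^2\le C\int_{n-1}^{n+2}\big(\cD(\sigma,s)+\cD(\sigma',s)\big)ds .$$
We integrate in $z$ and use that $\partial U_n$ is bounded in $L^2(\mathcal C)$. This gives $\dot\Gamma(\sigma)\cdot\partial U_n\to0$ in $L^2(\mathcal C)$. By homogeneity, every limit $U_\infty$ at $x_0$ is constant in the direction $\dot\Gamma(\sigma)$.

Now write $\mathcal M$ locally as a Lipschitz graph, and apply this to its coordinate lines. By Fubini's theorem, at $\mathcal H^{N-1}$-almost every $x_0\in\mathcal M\cap\cR$, every limit $U_\infty$ is constant along the tangent space of the graph of $T|_{\mathcal M}$. This space has dimension $N-1$, and it is spacelike because $x_0\in\cR$.

After a Lorentz transformation, $U_\infty$ depends only on $(t,x_1)$. Such a transformation acts on profiles by a diffeomorphism of $\overline B$ and a smooth positive factor. So the new profile $v(y_1)$ is still in $H^1(B)$. Since $\frac{N-1}2<a+1$, this and Hardy's inequality give
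$$\int_{-1}^1\big(v'^2(1-y_1^2)+v^2\big)(1-y_1^2)^a\,dy_1<\infty .$$
Merle and Zaag \cite[Proposition 1]{MZ4} proved that, in one space dimension and for any $p>1$, the only nonzero stationary solutions with this property are the functions $\pm\kappa(d,\cdot)$, $|d|<1$. The family (\ref{kappa}) is preserved by Lorentz transformations, so $w_\infty$ belongs to it up to a sign. \eop

\end{document}
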